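\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\calclayout

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\tp}{\mathrm{top}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
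\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Supersingular twists and the BSD conjecture]{Supersingular twists and the conjecture of Birch and Swinnerton-Dyer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a power $q$ of $2$. We consider the universal Weierstrass equation over $\F_q(t)$, with the constant term allowed a pole along the Hasse divisor. We show that $100\%$ of these curves, ordered by the degrees of their coefficients, have analytic rank at most one, and hence satisfy the full conjecture of Birch and Swinnerton-Dyer. In particular, for almost every elliptic curve ordered by height, the conjecture holds for almost all quadratic twists with poles bounded by the Hasse divisor.

These twists all have the same $2$-Selmer conditions at the supersingular places, and their $2^\infty$-Selmer groups vary polynomially. We express the leading terms of the polynomials through a Frobenius difference equation on the zeros of $dj$. A Vandermonde argument then shows that they equidistribute.
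\end{abstract}

\maketitle

\section{Introduction}

Let $K=\F(t)$, where $\F=\F_q$ and $q$ is a fixed power of $2$. For an elliptic curve $E/K$, write $r(E)$ for the order of vanishing of $L(E,s)$ at $s=1$.

\subsection{Summary}
Yun and Zhang \cite{YZ} and Shnidman \cite{Sh} express higher central derivatives of $L$-functions as intersection numbers of cycles on moduli of shtukas. The goal behind these formulas is the conjecture of Birch and Swinnerton-Dyer (BSD). The cycles with one leg are Heegner points, and they prove BSD when $r(E)=1$, in every characteristic \cite{Qiu}. The minimalist conjecture predicts that more legs are almost never needed: $r(E)\le 1$ should hold for $100\%$ of elliptic curves.

For curves ordered by height, this is known in the limit $q\to\infty$; see \cite{FLR}. Over a fixed global field one has bounded Selmer averages \cite{dJ,Ach}, and BSD for a majority of curves over $\Q$ \cite{BSZ}. For the quadratic twists of one fixed curve over $\Q$, BSD is now known with density one, by the work of Smith \cite{Sm1,Sm2} and the converse theorem announced in \cite{OAI}. Ellenberg and Landesman \cite{EL} treat twists over function fields of odd characteristic, again with $q\to\infty$.

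Here we prove a density one theorem, with $q$ fixed, for the family
\begin{equation}\label{family}
E_a\colon\quad y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+\frac{a_7}{a_1},\qquad a_i\in\F[t],\quad \deg a_i\le ih .
\end{equation}
The usual family of curves of height $h$ is the locus $a_7=a_1a_6$. Given coprime $a_1$ and $a_3$, the discriminant and the $j$-invariant have exactly the same distribution in the two families.

\subsection{Precise statement of results}
Let $\cA_h$ be the set of all $a=(a_1,a_2,a_3,a_4,a_7)$ as in \eqref{family}.

\begin{bigtheorem}\label{main}
As $h\to\infty$, the proportion of $a\in\cA_h$ for which $E_a$ is an elliptic curve with $r(E_a)\le1$ tends to $1$. For these curves, $\operatorname{rank}E_a(K)=r(E_a)$, the Tate-Shafarevich group is finite, and the BSD leading term formula holds.
\end{bigtheorem}

For $c\in K$, let $E^c$ be the twist of $E$ by the extension $w^2+w=c$. The Hasse divisor $H_E$ of an ordinary $E$ is the divisor of $a_1$ in a minimal model. Its degree is the height of $E$.

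\begin{bigtheorem}\label{twists}
Let $\varepsilon>0$. For $100\%$ of elliptic curves $E/K$, ordered by height, at least $1-\varepsilon$ of the twists $E^c$ with $\operatorname{div}(c)\ge -H_E$ satisfy $r(E^c)\le 1$ and BSD.
\end{bigtheorem}

\begin{remark}
Smith's method varies the primes in the conductor of the twist, and these must be large compared with the curve. In Theorem \ref{twists} the primes are dictated by the curve, and the conductor of the character is at most the sixth root of the discriminant.
\end{remark}

\subsection{Questions}
These results fall short of the two main problems. We prove no case of BSD with $r(E)\ge2$. We also do not prove the minimalist conjecture for the usual family, which has density about $q^{-h}$ in $\cA_h$. That conjecture asks whether the single twist $c=0$ in Theorem \ref{twists} is typical, for most $E$. Is it?

\subsection{Methods}
At a supersingular place, $E$ is cohomologically trivial in weakly ramified extensions; compare \cite{EN}. The Selmer groups of the twists are therefore governed by one matrix over a group ring, as in Mazur and Rubin \cite{MR}. If $r(E^c)\ge2$, then $c$ satisfies a congruence $\Phi(c)\equiv0$ modulo a high power of $2$, for an element $\Phi$ of that group ring. Following an idea of Smith \cite{Sm1}, we study the $m$-th binary digit of $\Phi$ through its $m$-fold differences. These define a multilinear form, and we must show that its bias, in the sense of \cite{GW}, is small.

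Smith obtains such bounds from the Chebotarev theorem. We have no primes to vary, so we use the explicit descent of Kramer and Voloch \cite{Kr,Vo} (see also \cite{Ul}) to write the form in terms of a system of semilinear equations. Lemma \ref{moore}, a version of the classical Moore determinant argument, lets us discard all terms involving a positive power of Frobenius. What remains is a question about partial fractions.

\subsection{Outline}
Section 2 makes $2$-descent explicit and isolates a set of good equations of density close to $1$. Section 3 constructs $\Phi$ and computes its differences. Section 4 bounds their bias and proves the theorems.

\subsection{Notation}
We write $\wp(x)=x^2+x$ and $f'=df/dt$. The symbol $\Tr$ denotes the trace to $\F_2$, and $\EE$ an average. The $q$-power Frobenius $\varphi$ acts on $\bar\F(t)$ through the coefficients. We view $a_i$ as a section of $\co(ih)$, so that it has a multiplicity at $\infty$.

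Implied constants may depend on $q$ and on the parameters $S,M,M_1,M_2,\nu,\delta$ below, but never on $h$ or $a$. We put $\Lambda=\Z/2^\nu$. For a finite abelian $2$-group $\mathbb G$, the ring $\Lambda[\mathbb G]$ is local and self-injective, so its free, projective and injective modules coincide.

\section{Descent in characteristic two}

\subsection{Regular equations}
Put $b_8=a_1a_7+a_1a_3a_4+a_2a_3^2+a_4^2$. Then $j=a_1^{12}/\Delta$, where
\[
\Delta=a_1^4b_8+a_3^4+a_1^3a_3^3,\qquad \Delta'=a_1^2Z^2,\qquad Z^2=a_1^2b_8'+a_3^2(a_1a_3)'.
\]
Here $Z$ is a polynomial, viewed as a section of $\co(5h-1)$. Twisting by $c=\gamma/a_1$, with $\deg\gamma\le h$, replaces $(a_2,a_7)$ by $(a_2+\gamma a_1,a_7+\gamma a_3^2)$. This preserves $\cA_h$ and fixes $a_1,a_3,b_8$.

If $\gcd(a_1,a_3)$ has bounded degree, then $a_1a_7+a_2a_3^2$ is uniformly distributed in a subspace of $H^0(\co(8h))$ of bounded codimension. So, at the cost of a bounded factor, we may bound probabilities by fixing $a_1,a_3$ and taking $b_8$ uniform.

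Let $S\ni\infty$ be a finite set of places and let $M\ge1$. Call $a$ \emph{regular} if $a_1Z\Delta$ has multiplicity at most $M$ on $S$, and at most $1$ elsewhere. This bounds $\deg\gcd(a_1,a_3)$.

\begin{lemma}\label{regular}
Given $\varepsilon>0$, there are $S$ and $M$ such that at least $1-\varepsilon$ of $\cA_h$ is regular, for all large $h$.
\end{lemma}

\begin{proof}
Discarding a small proportion, we may assume that $\gcd(a_1,a_3)$ and the largest square factor of $a_1$ have bounded degree. A place $v\mid a_1$ of large degree then divides neither $\Delta\equiv a_3^4$ nor $Z^2\equiv a_3^3a_1'$.

Take $b_8=A^2+tB^2$ uniform. Then $Z=a_1B+Z_0$ with $Z_0$ fixed, and $\Delta-a_1^4A^2$ is independent of $A$. Let $v\nmid a_1$ have degree $d$. The event $v^2\mid Z\neq0$ has probability at most $q^{-\min(2d,4h)}$, and requires $d\le5h/2$. The event $v\mid\gcd(Z,\Delta)$ has probability $q^{-2d}$ if $d\le4h$. A nonzero $Z$ has at most one prime factor of larger degree, and it divides $\Delta$ with probability at most $q^{-4h}$. The sum of these bounds over $d>d_0$ is small when $d_0$ is large. Let $S$ consist of the places of degree at most $d_0$, and then take $M$ large.
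\end{proof}

From now on $a$ is regular and $E=E_a$. Let $\Sigma$ and $\cZ$ be the zero loci of $a_1$ and $Z$ outside $S$. Thus $\deg\Sigma=h-O(1)$. Let $\cC^0$ be the space of functions with at most simple poles on $\Sigma$, no other poles, and a zero at $\infty$.

Outside $S\cup\Sigma$, the reduction of $E$ is ordinary or of type $I_1$. At $v\in\Sigma$, the local twist $E_0$ of $E$ by $a_7/(a_1a_3^2)$ has good supersingular reduction.

\subsection{The Kummer map}
Write $E$ as $Y^2+XY=X^3+A_2X^2+A_6$, with $A_2=(a_1a_2+a_3)/a_1^3$ and $A_6=1/j$. Put $\Omega=d\Delta/\Delta=dA_6/A_6\ne0$. Let $F$ be a separable algebraic extension of $K$, or a completion of such a field at a discrete place. Since $A_6$ is not a square in $F^s$, the group $E(F^s)$ has no $2$-torsion. Hence the flat cohomology is
\[
H^1(F,E[2^\nu])=\big(E(F^s)/2^\nu\big)^{\Gal(F^s/F)}.
\]

\begin{proposition}\label{kummer}
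There is a functorial isomorphism $H^1(F,E[2])\cong F$, unchanged by quadratic twisting, with the following properties.
\begin{enumerate}[$(a)$]
\item The image of $f\in F^\times/2=H^1(F,\mu_2)$ is the element $\psi$ with $\psi^2=\lambda'$, where $\lambda=d\log f/\Omega$. Moreover $\wp(\lambda)=\psi^2\Delta/\Delta'$.
\item The class $\psi$ of a point $(X,Y)$ satisfies $\psi^2\Delta/\Delta'=A_6/X^2+\wp(d\log X/\Omega)$.
\item If $F$ is a local field, the Tate pairing is $(\psi,\psi_1)=\Tr\res(\psi\psi_1dt)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Verschiebung $E^{(2)}\to E$ is \'etale, and is given on $X$-coordinates by $f\mapsto f+A_6/f$. Descent along Frobenius sends a point of $E^{(2)}$ to its $X$-coordinate modulo squares \cite{Kr}. Hence $E(F^s)/2=F^{s\times}/\langle F^{s\times2},A_6\rangle$, which is the group of logarithmic forms $\lambda\Omega$ modulo $\Omega$.

The derivation $D=d/\Omega$ satisfies $D^2=D$. By Cartier's criterion, $\lambda\Omega$ is logarithmic if and only if $D\lambda=\wp(\lambda)$. Given $\psi\in F^s$, the element $\mu=\psi^2\Delta/\Delta'$ satisfies $D\mu=\mu$, so the two roots of $\wp(\lambda)=\mu$ meet this criterion. This gives the isomorphism and $(a)$. If $X=f+A_6/f$, then $\lambda=DX/X+A_6/(fX)$, which gives $(b)$.

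The image of $\psi_1$ in $H^1(F,\Z/2)$ is the class of $\psi_1^2\Delta/\Delta'$. If $\psi$ comes from $f\in F^\times$, Schmid's residue formula gives
\[
(\psi,\psi_1)=\Tr\res(\lambda\psi_1^2dt)=\Tr\res(\psi\psi_1dt),
\]
because $\lambda-t\psi^2$ is a square. Every $\psi$ is of this form over a finite separable extension, and $\psi_1$ is a trace from that extension. So $(c)$ follows from the projection formula.
\end{proof}

By the normal basis theorem and d\'evissage, $H^1(F,E[2^\nu])$ is free over $\Lambda[\Gal(F/F_0)]$ for every finite abelian $2$-extension $F/F_0$ of such fields.

\subsection{Local conditions}
A local class is \emph{Kummer} if it comes from a point.

\begin{lemma}\label{ct}
Let $F/K$ be a finite extension generated by constants and by roots of equations $\wp(w)=c$ with $c\in\cC^0$. For $v\notin S$, the $2$-adic completion of $E(F\otimes K_v)$ is cohomologically trivial under $\Gal(F/K)$. Its image in $H^1(F\otimes K_v,E[2])$ is unchanged if $E$ is replaced by $E^c$ with $c\in\cC^0$, or by $E_0$ when $v\in\Sigma$.
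\end{lemma}

In particular, a class over a subfield is Kummer at $v$ if it becomes Kummer over $F$.

\begin{proof}
For $v\notin\Sigma$, cohomological triviality follows from Lang's theorem. Let $v\in\Sigma$, and consider $E_0$ first. By inflation and restriction, it suffices to treat a single quadratic step. It is either unramified, when Lang's theorem applies, or has ramification break $1$. In the second case, the points of the reduction form a group of odd order, so we may pass to the formal group. Its law is $x+y+a_1xy+\cdots$, so it has a filtration with additive quotients $\mathfrak m^{2i+1}/\mathfrak m^{2i+3}$. These are free over $\F_2[\Z/2]$, since the involution sends $\pi^{2i+1}$ to $\pi^{2i+1}(1+u\pi)$ with $u$ a unit.

Now let $N$ be the completed group of points of $E$ (of $E_0$, if $v\in\Sigma$) over the quadratic algebra over $F\otimes K_v$ that defines a twist. The same argument shows that $N$ is cohomologically trivial, and it is torsion-free. So both eigenspaces $N^\pm$ are cohomologically trivial under $\Gal(F/K)$, and $N^+/2=(N/2)^{\Z/2}=N^-/2$. This proves the remaining claims.
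\end{proof}

\begin{lemma}\label{local}
Let $F$ be the completion of $\bar\F(t)$ at a point $z$, with integers $\co$. Let $\psi\in F$ be Kummer.
\begin{enumerate}[$(a)$]
\item If $z\notin S\cup\cZ$, then $\psi\in\co$.
\item If $z\in\cZ$, then $\psi=r/(t-z)+\psi^\circ+O(t-z)$, with
\[
\psi^\circ=\sqrt{\alpha r}+\alpha r^2+\beta r .
\]
Here $\alpha\in\co_\cZ^\times$ and $\beta\in\co_\cZ$ depend only on $\Delta$, and are evaluated at $z$.
\item If $z\in S$, then $\psi$ has a pole of order at most $M_1=M_1(M)$.
\item If $z\in\Sigma$ and $\wp(w)\in F$ has a simple pole, the Kummer classes over $F(w)$ lie in $\co+\co w^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For ordinary or $I_1$ reduction, Kummer classes come from units $f\in\co^\times$. If $z\notin\cZ$, then $\lambda$ is integral, and so is $\psi^2=\lambda'$. If $z\in\cZ$, put $\pi=t-z$. Then $\lambda=\lambda_2\pi^{-2}+r^2\pi^{-1}+\cdots$. Since $\Delta/\Delta'$ has derivative $1$, it equals $\delta_0\pi^{-2}+\delta_2+\pi+\cdots$, with $\delta_0\neq0$. The identity $\wp(\lambda)=\psi^2\Delta/\Delta'$ gives
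\[
\lambda_2^2=\delta_0r^2,\qquad \lambda_2+r^4=\delta_0(\psi^\circ)^2+\delta_2r^2 .
\]
This is $(b)$, with $\alpha=\delta_0^{-1/2}$.

At $z\in S$, the valuations of $A_6$ and $\Omega$ are bounded, and that of $A_2$ is bounded below. We have $A_6/X^2=X+A_2+\wp(Y/X)$. If $v(X)$ is large, the differentials of the two sides have valuations $-2v(X)+O(1)$ and at least $-v(X)-O(1)$. So $v(X)$ is bounded above, and $(c)$ follows from Proposition \ref{kummer}$(b)$.

Let $z\in\Sigma$. We may use $E_0$ in the form $y^2+\pi xy+y=x^3$, with $\pi$ a uniformizer, and differentiate with respect to $\pi$. This multiplies $\psi$ by a unit of $\co$. Then $\Delta=1+\pi^3$ and $X=U/\pi^3$, where $U=1+\pi x$. Proposition \ref{kummer}$(b)$ becomes
\[
U^2\psi^2=x+\pi Ux'+\Delta x'^2 .
\]
It suffices to treat points of the formal group. Put $\zeta=x/y$ and $e=1+\pi\zeta$, so that $x^2\zeta^2=xe+\zeta$ and $ex'=x\zeta+U\zeta'$. Substituting gives $e^2\psi^2=\zeta+\pi e\zeta'+\Delta\zeta'^2$. Writing $\zeta=p^2+\pi s^2$, we get
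\[
e\psi=p+\pi ps+s^2 .
\]
Over $F$, both $p$ and $s$ are integral, which finishes $(a)$. The extension $F(w)$ has different exponent $2$, and $s^2=\zeta'$. So in that case $s\in\co+\co w$, while $p$, $\pi s$ and $\pi s^2$ are integral. Thus $\psi-s^2$ lies in the ring of integers $\co+\co\pi w$. This ring is contained in $\co+\co w^2$, which proves $(d)$.
\end{proof}

\subsection{Good equations}
Let $\cR$ be the $\F_2$-space of $\psi\in\bar\F(t)$ which are Kummer outside $S$ and have poles of order at most $M_1$ on $S$. It is unchanged by twisting by $\cC^0$, and it contains the $2$-Selmer groups of all these twists over $\bar\F(t)$. Call $a$ \emph{good} if the following conditions hold.
\begin{enumerate}[(G1)]
\item $\dim\cR^\varphi\le M_2$.
\item $\Sigma$ contains places $v_1,\dots,v_\nu$ whose degrees $d_i$ satisfy $d_1\ge\delta h$, $d_{i+1}>2d_i$ and $\sum d_i\le h/400$.
\item No nonzero $\psi\in\cR^\varphi$ vanishes at a place of $\Sigma$ of degree at least $\delta h$.
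\item Let $\psi\in\cR^\varphi$ and $\psi_1\in\cR$ be independent over $\F_2$, with $\varphi\psi_1-\psi_1\in\F_2\psi$. If $f_1\psi_1+f\psi+f_0$ vanishes on $\Sigma$, where $f_1,f,f_0\in\F_{q^2}[t]$ have degree at most $h/100$, then $f_1=0$.
\end{enumerate}

\begin{proposition}\label{good}
Fix $S$, $M$ and $\varepsilon>0$. There is an $M_2$, and for each $\nu$ a $\delta>0$, such that at most $\varepsilon$ of $\cA_h$ is regular but not good, for all large $h$.
\end{proposition}

\begin{proof}
A unique twist of $E$ by $\cC^0$ is integral along $\Sigma$. By Lemma \ref{local}$(c)$ and local duality, its $2$-Selmer group has bounded index in $\cR^\varphi$. After a fixed rescaling at $S$, it is given by an integral Weierstrass equation of height $H=h+O(1)$, and each such equation arises from at most $q^h$ tuples $a$. A curve of height $h'$ has $O(q^{7H-h'})$ such equations. Achenjang \cite{Ach} proves that the average size of $\Sel_2$ is bounded, so the sum of $|\Sel_2|$ over curves of height $h'$ is $O(q^{10h'})$. Hence $\sum_a|\cR^\varphi|=O(q^{17h})=O(|\cA_h|)$, and Markov's inequality handles (G1).

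By the second moment method, a random polynomial of degree $h\geq 2Cx$ has a prime factor of degree in $[x,Cx]$ with probability $1-O(1/\log C)$. This handles (G2).

For the rest, fix $a_1,a_3$ and take $b_8$ uniform. Consider subspaces $W\subset\cR$ of dimension $d\in\{1,2\}$, on which $\varphi$ acts unipotently. Prescribe this action and the restriction map from $W$ to functions on $\Sigma$. If $d=2$, suppose that this map is injective. We claim that
\begin{equation}\label{count}
\mathrm{Prob}(a\text{ is regular and such a }W\text{ exists})\le q^{-dh+o(h)} .
\end{equation}
For (G3), sum \eqref{count} over the $O(q^{h-\delta h})$ possible restrictions. If (G3) holds and $v_1$ exists, the span of a pair in (G4) restricts injectively, since a nonzero kernel would contain a $\varphi$-fixed vector. A violation of (G4) leaves $O(q^{1.08h})$ possible restrictions. So the claim proves the proposition.

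For $\psi\in W$, write $\psi^2\Delta/\Delta'=g+\wp(y)$, where the partial fraction expansion of $g$ has only terms of odd order and a constant, and that of $y$ has no constant. Both $g$ and $y$ are additive and $\varphi$-equivariant in $\psi$. The function $g$ has bounded poles on $S$, at most simple poles on $\Sigma$, and no other poles. Its residues on $\Sigma$ are $\psi|_\Sigma$ times units depending only on $a_1,a_3$. So there are $O(1)$ choices for $g$. The form
\[
\omega=(g+y)\Omega=\psi^2dt+y^2\Omega
\]
vanishes on $\Sigma$, is regular on $\cZ$, and has $O(1)$ possible polar parts on $S$. At a root $z$ of the monic prime-to-$S$ part $\Delta_0$ of $\Delta$, it has residue $y(z)^2$, and $\wp(y(z))=g(z)$. Fix all the bounded data, including $\Delta/\Delta_0$. The residue theorem gives
\begin{equation}\label{resid}
\sum_{\Delta_0(z)=0}\mathbf c(z)\cdot y(z)^2=\res_S(\mathbf c\cdot\omega)
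\qquad\text{for all }\mathbf c\in\big(W\otimes_{\F_2}(\bar\F\otimes_\F\cC^0)\big)^\varphi .
\end{equation}
There are $q^{d\deg\Sigma}$ such $\mathbf c$, and the right side does not depend on $\Delta_0$.

The equations $\wp(y)=g$ define a $W^\vee$-torsor $\mathcal Y$ over $\mathbb P^1_\F\setminus(\Sigma\cup S)$. Let $\tau_{\mathbf c}$ be the Artin representation induced from the Artin-Schreier character of $\mathbf c\cdot y^2$ on $\mathcal Y$. It has dimension $2^d$ and conductor $O(h)$. The polynomial $\Delta_0$ is squarefree of degree $12h-O(1)$, and lies in a fixed invertible class modulo $4\Sigma$. Detect this class by Dirichlet characters $\xi$, and detect \eqref{resid} by averaging over $\mathbf c$. The number of possible $\Delta_0$ is then at most
\[
\EE_{\mathbf c}\,\EE_\xi\,\Big|\sum_{\Delta_0}\ \prod_{v\mid\Delta_0}\operatorname{tr}(\tau_{\mathbf c}\otimes\xi)(\mathrm{Frob}_v)\Big|,
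\]
where the sum is over squarefree monic polynomials of the given degree, prime to $\Sigma\cup S$. The inner sum is at most $q^{12h+o(h)}$. By Weil's Riemann hypothesis it is at most $q^{6h+o(h)}$, unless $\xi^{-1}$ is a geometric constituent of $\tau_{\mathbf c}$. If there are $O(1)$ such exceptional pairs, the total is at most $q^{6h+o(h)}+q^{(8-d)h+o(h)}$. Dividing by the number $q^{8h+1}$ of $b_8$ gives \eqref{count}.

Suppose $\mathcal Y$ is geometrically connected, as it is when $d=2$. For an exceptional pair, the character of $\mathbf c\cdot y^2$ is invariant under $W^\vee$. So each coordinate of $\mathbf c$ lies in $g(W)+\bar\F$, leaving $O(1)$ pairs. Next suppose $d=1$ and $g$ is a constant outside $\wp(\F)$. Then $\varphi$ exchanges the two geometric constituents of $\tau_{\mathbf c}$, so an exceptional pair has $\mathbf c=0$.

Finally, suppose $d=1$ and $g\in\wp(\F)$. Then $\lambda\in K$, so $\lambda\Omega=d\log f$ for a monic squarefree $f\ne1$, and $f'$ vanishes on $\Sigma$. The prime-to-$S$ part of $f$ divides $\Delta_0$. Replacing $\lambda$ by $\lambda+1$ if necessary, this part has degree at most $6h$. There are $O(q^{n-h})$ such $f$ of degree $n$, and each occurs with probability $O(q^{-n})$. The total is $O(hq^{-h})$.
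\end{proof}

\section{The family of twists}

Fix a good $a$. By (G1), there is a place $s_0\notin S$ of degree $O(\log h)$, prime to $a_1Z\Delta$, at which no nonzero element of $\cR^\varphi$ vanishes. We use the same $s_0$ for all twists of $a$ by $\cC^0$. Put $S'=S\cup\{s_0\}$ and $\mathfrak s=(M_1+1)S+s_0$. Let $\cC\subset\cC^0$ consist of the functions vanishing on $\mathfrak s$.

\subsection{Interpolation of Selmer groups}
Choose roots $w_c$ of $\wp(w_c)=c$, additively in $c\in\cC$. They generate an extension $L/K$ with group $G$. Write $gw_c=w_c+c(g)$. Each $v\in S'$ splits completely in $L$, and has a \emph{distinguished} place above it, where all the $w_c$ vanish. Let $K_n$ be the constant extension of degree $n=2^{\nu+1}$, with group $\Gamma=\langle\varphi\rangle$, and put $F=K_nL$.

We use the duality theorems for flat cohomology \cite[III.6--8]{ADT}, \cite{Ces}. The local Tate pairings on $H^1(\,\cdot\,,E[2^\nu])$ are perfect and symmetric, and each Kummer image is its own annihilator. The global classes form their own annihilator in the restricted product of the local groups.

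Put
\[
\mathbb H=\bigoplus_{v\in S'}H^1(K_n\otimes K_v,E[2^\nu]),\qquad \cL^0=\bigoplus_{v\in S'}E^0(K_n\otimes K_v)/2^\nu,
\]
where $E^0$ is the identity component of the N\'eron model. Both are free over $\Lambda[\Gamma]$. The points of $E^0$ are the universal norms from unramified extensions. So a class is orthogonal to $\cL^0$ if and only if it becomes Kummer over an unramified extension.

Let $\cI^\perp\subset\mathbb H/2$ consist of the $\psi$ with poles bounded by $M_1S+s_0$, and let $\cI$ be its annihilator. By Lemma \ref{local}, $\cI$ lies in the image of $\cL^0/2$. Since $\cI$ and $\cL^0$ are projective profinite modules over $\F_2[\Gamma]$ and $\Lambda[\Gamma]$, we may lift $\cI$ to an open direct summand $\cL^-\subset\cL^0$, with $\cL^-/2\cong\cI$. It injects into $\mathbb H$. Let $\cL^+\subset\mathbb H$ be its annihilator, and set
\[
V=\cL^+/\cL^-,\qquad Q=\cL^0/\cL^- .
\]
These are free $\Lambda[\Gamma]$-modules of rank $O(\log h)$, and the natural map $Q\to V$ has isotropic image.

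Let $\cU^\pm$ be the group of adelic classes over $F$ which are Kummer outside $S'$, and lie in $\cL^\pm[G]$ above $S'$. These two groups are exact annihilators. A $2$-torsion, Galois invariant global class in $\cU^-$ is an element of $\cR^\varphi$ vanishing at $s_0$. So $\cU^-$ contains no nonzero global class. By duality, $H^1(F,E[2^\nu])$ surjects onto the quotient of the adelic classes by $\cU^+$. This quotient is free over $\Lambda[\Gamma\times G]$, by Lemma \ref{ct}. Hence the kernel
\[
\cP=H^1(F,E[2^\nu])\cap\cU^+
\]
is free too, and it embeds as an isotropic submodule of $V[G]$.

Write $\cP=P[G]$, with $P$ free over $\Lambda[\Gamma]$. Let $\loc\colon\cP\to V$ be localization at the distinguished places. For $e\in P$ and $c\in\cC$, define
\[
N_ce=\sum_{g\in G}(-1)^{c(g)}ge,\qquad e(c)=\loc(N_ce).
\]
The map $N_c$ identifies $P$ with the $c$-eigenspace of $\cP$. Isotropy of $\cP$ gives
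\begin{equation}\label{iso}
(e(c),e^*(c))=0\qquad\text{for all }e,e^*\in P .
\end{equation}

\subsection{A congruence}
In $\Lambda[\Gamma]$, put $\sD=\varphi-1$, $\partial_0=\sum_j\varphi^j$ and $\partial_1=-\sum_jj\varphi^j$. Then $\sD\partial_1=\partial_0$. For $N$ free and $i=1,2$, the map $\partial_{i-1}$ identifies $N/\sD^i$ with $N[\sD^i]$. Let $2^\kappa$ kill the $2$-parts of the geometric component groups at $S$. We may take $\kappa$ to depend only on $M$.

Call $c\in\cC$ \emph{bad} if $r(E^c)\ge2$.

\begin{lemma}\label{classes}
If $c$ is bad, there are $e_0,e_1\in P$ and $b\in\Z_2$ with the following properties.
\begin{enumerate}[$(a)$]
\item The classes $x=N_c\partial_0e_0$ and $x_1=N_c\partial_1(be_0+\sD e_1)$ reduce modulo $2$ to independent elements of $\cR$.
\item $2^\kappa\loc x$ and $2^\kappa\loc x_1$ are the images of elements $l,l_1\in Q$ with $\sD l=0$ and $\sD l_1=bl$.
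\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the minimal elliptic surface of $E^c$ over $\bar\F$. The space $H^2(\mathcal E,\Q_2(1))$ is the slope one part of crystalline cohomology, and carries the corresponding normalized Frobenius eigenvalues \cite[II.5]{Ill}, \cite[\S5]{Mi}. The Brauer group of $\mathcal E$ is the Tate-Shafarevich group of $E^c$ over $\bar\F(t)$ \cite[\S4]{Gr}. Removing the classes of the zero section and the fiber components, we find that $r(E^c)$ is the multiplicity of $1$ in the characteristic polynomial of $\varphi$ on the lattice $T_2\Sel_{2^\infty}(E^c/\bar\F(t))$.

This lattice therefore has a saturated sublattice with basis $x,x_1$, where $\sD x=0$ and $\sD x_1=bx$. Modulo $2^\nu$ these classes are defined over $K_n$, and they restrict to the $c$-eigenspace of $\cP$. Both $x$ and $x_1-bN_c\partial_1e_0$ are killed by $\sD$, which defines first $e_0$ and then $e_1$. This proves $(a)$.

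Above $S'$, the classes $2^\kappa x$ and $2^\kappa x_1$ lie in the $2$-adic completion of the unramified points of $E^0$, and satisfy the same relations there. Reducing modulo $2^\nu$ and applying Lang's theorem gives $(b)$.
\end{proof}

Fix such data for each bad $c$. For $i=1,2$, consider the map of free $\Lambda$-modules
\[
B^i_c\colon(P\oplus Q)/\sD^i\longrightarrow V/\sD^i,\qquad(e,l)\longmapsto e(c)-l .
\]
In Smith normal form, each basis vector of the source is multiplied by some $2^j$ with $0\le j\le\nu$. We call these $j$, together with $\operatorname{ord}_2(b)$, the \emph{exponents} of $c$.

The number of positive $j$ is $\dim\ker(B_c^i)[2]$. The $\Gamma$-invariants of this space map to $\cR^\varphi$. The kernel of that map comes from the kernels of $E^0(K_v)/2\to E(K_v)/2$ for $v\in S$, each of order at most $4$. So $c$ has at most
\[
N_0=3(M_2+2|S|)+1
\]
positive exponents. This bound does not depend on $\nu$.

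Let $0\le C<\ell$ and $2\ell\le\nu$. Say that a bad $c$ has a \emph{gap} if none of its exponents lies strictly between $C$ and $2\ell$. Partition $\cC$ into \emph{atoms}, according to the reduction modulo $2^\ell$ of the map $P\to V$, $e\mapsto e(c)$. There are $2^{O(\log^2h)}$ atoms.

\begin{proposition}\label{congruence}
Let $c_0$ be bad with a gap, and let $e_0,e_1,b$ be its data. Define
\begin{equation}\label{Phi}
\Phi(c)=\sum_{j\bmod n}\Big(e_1(c)-b\binom j2e_0(c),\ \varphi^je_0(c_0)\Big)\in\Lambda .
\end{equation}
Then $\Phi\equiv0\pmod{2^\ell}$ on the atom of $c_0$. If $c$ lies in this atom and is bad with a gap, then $\Phi(c)\equiv0\pmod{2^{2\ell-2C-2\kappa-1}}$.
\end{proposition}

\begin{proof}
Work modulo $2^{2\ell}$. For $c$ in the atom, put
\[
\langle e,e^*\rangle=\sum_j(e(c),\varphi^je^*(c_0))\varphi^j\in\Lambda[\Gamma].
\]
This is sesquilinear for the involution $\bar\varphi=\varphi^{-1}$. Since $e(c)\equiv e(c_0)\pmod{2^\ell}$, the identity \eqref{iso} gives
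\[
\langle e,e^*\rangle\equiv0\pmod{2^\ell},\qquad\langle e,e^*\rangle+\overline{\langle e^*,e\rangle}=0 .
\]
Let a subscript $i$ denote the coefficient of $\sD^i$ in $\Lambda[\Gamma]/\sD^3=\Lambda[\sD]/\sD^3$. Then $\Phi(c)=\langle e_1,e_0\rangle_0-b\langle e_0,e_0\rangle_2$, and the first claim follows.

Suppose $c$ has a gap, and $e(c_0)$ and $e^*(c_0)$ lie in the image of $Q$ modulo $\sD^i$. By Smith normal form, we may change $e$ by a multiple of $2^{\ell-C}$ so that $e(c)$ lies in the image of $Q$ modulo $\sD^i$. That image is isotropic. Hence, for the original $e$,
\begin{equation}\label{tangent}
\langle e,e^*\rangle\equiv0\pmod{(2^{2\ell-C},\sD^i)} .
\end{equation}

If $\operatorname{ord}_2(b)\ge2\ell$, Lemma \ref{classes}$(b)$ lets us apply \eqref{tangent} with $i=1$ to $2^\kappa e_1$ and $2^\kappa e_0$. This proves the second claim. Otherwise $\operatorname{ord}_2(b)\le C$, and we apply \eqref{tangent} with $i=2$ and $e=e^*=2^\kappa(be_0+\sD e_1)$. As $\bar\sD\equiv-\sD+\sD^2$, skew-symmetry gives
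\[
\langle e_0,e_0\rangle_1=-2\langle e_0,e_0\rangle_2,\qquad\langle e_0,e_1\rangle_0=-\langle e_1,e_0\rangle_0 .
\]
So $\langle e,e\rangle_1=2^{2\kappa+1}b\,\Phi(c)$, and the claim follows again.
\end{proof}

\subsection{Differences as residues}\label{ss:differences}
The function $\Phi$ has the shape $\sum_{g\in G}\Phi_g(-1)^{c(g)}$. For any function of this shape, the $m$-fold difference in directions $c_1,\dots,c_m$ is congruent modulo $2^{m+1}$ to $2^m\theta_\Phi$, where
\[
\theta_\Phi(c_1,\dots,c_m)=\sum_g\Phi_g\,c_1(g)\cdots c_m(g)\in\F_2 .
\]

Let $2\le m<\nu$. Put $\Sigma_i=\{v_i\}$ for $i<m$, and let $\Sigma_m$ be the rest of $\Sigma$. We restrict $c_i$ to the subspace $\cC_i\subset\cC$ of functions with poles only on $\Sigma_i$. Let $R=\F_2[\epsilon_1,\dots,\epsilon_m]/(\epsilon_i^2)$. Let $\sigma$ act on coefficients by squaring, and fix the $\epsilon_i$. Put
\[
\mathbf w=\prod_i(1+\epsilon_iw_{c_i}^2),\qquad u=\sigma(\mathbf w)/\mathbf w=\prod_i(1+\epsilon_ic_i^2),
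\]
so that $\mathbf w^2=u^2=1$.

Let $e\in P$ have reduction $\Psi\in F$ modulo $2$. Define
\[
\widehat\Psi=\sum_{g\in G}g\Psi\prod_i(1+\epsilon_ic_i(g)),\qquad\boldsymbol\psi=\mathbf w\widehat\Psi .
\]
Then $\boldsymbol\psi$ is $G$-invariant, so it lies in $K_n\otimes R$. For $I\subset\{1,\dots,m\}$, the coefficient of $\epsilon_I=\prod_{i\in I}\epsilon_i$ in either expression is multi-additive in $(c_i)_{i\in I}$.

The coefficients of $\widehat\Psi$ are Kummer over $K_n(w_{c_1},\dots,w_{c_m})$ outside $S'$, and at most one $w_{c_i}$ ramifies at each place. By Lemma \ref{local}$(a,d)$, $\boldsymbol\psi$ is regular outside $S'\cup\cZ$, and in particular on $\Sigma$. Its poles on $S'$ are bounded by $M_1S+s_0$. Let $r$ and $\boldsymbol\psi^\circ$ be its residues and constant terms on $\cZ$. Since $\mathbf w'=0$, Lemma \ref{local}$(b)$ gives
\begin{equation}\label{difference}
\boldsymbol\psi^\circ=\sigma^{-1}(\alpha ur)+\alpha u\,\sigma r+\beta r .
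\end{equation}

For two such elements $\boldsymbol\psi,\boldsymbol\psi_1$, set $\epsilon_m=0$ and define
\[
Y(\boldsymbol\psi,\boldsymbol\psi_1)=\sigma^{-1}\big(\alpha u\,(r\,\sigma r_1+r_1\,\sigma r)\big).
\]
This is biadditive and alternating. By \eqref{difference},
\begin{equation}\label{Yeq}
Y+\sigma Y=\big(\res_z\boldsymbol\psi\boldsymbol\psi_1dt\big)_{z\in\cZ}.
\end{equation}
The subscript $\tp$ denotes the coefficient of $\epsilon_1\cdots\epsilon_{m-1}$.

\begin{proposition}\label{top}
Let $\Phi$ be as in \eqref{Phi}. Let $\boldsymbol\psi$ and $\boldsymbol\psi_1$ be attached to $\partial_0e_0$ and $\partial_1(be_0+\sD e_1)$. Then $Y=Y(\boldsymbol\psi,\boldsymbol\psi_1)$ has coefficients in $\co_\cZ$, and $\theta_\Phi$ differs from
\[
\theta=\Tr_{\co_\cZ}(c_mY_\tp)
\]
by a sum of $O(\log h)$ products of two multilinear forms, each involving a proper subset of the variables.
\end{proposition}

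\begin{proof}
First take any two elements of $P$, with associated $\boldsymbol\psi,\boldsymbol\psi_1$. Write $X=X^-+\epsilon_mX^+$, for $X$ with coefficients in $R$. Pairing the first element at $c$ with the second at $c_0$ gives a function of $c$. Its form is the top coefficient of $(\loc\widehat\Psi^+,\loc\widehat\Psi_{1,\emptyset})$, where $\widehat\Psi_{1,\emptyset}$ is the constant coefficient. Replacing $\widehat\Psi_{1,\emptyset}$ by $\widehat\Psi_1^-$ changes this by $O(\log h)$ products of the stated kind, since the pairing factors through $V/2$.

We have $\widehat\Psi^+\widehat\Psi_1^-=(\boldsymbol\psi^++w_{c_m}^2\boldsymbol\psi^-)\boldsymbol\psi_1^-$. The second term has no residue at the distinguished places, because $w_{c_m}$ vanishes on $\mathfrak s$ there. By Proposition \ref{kummer}$(c)$ and the residue theorem,
\[
(\loc\widehat\Psi^+,\loc\widehat\Psi_1^-)=\Tr\big(r^+\boldsymbol\psi_1^{\circ-}+r_1^-\boldsymbol\psi^{\circ+}\big),
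\]
with the trace taken from $\co_\cZ\otimes\F_{q^n}$. Substitute \eqref{difference}. The operator $\sigma^{-1}\alpha u^-+\alpha u^-\sigma+\beta$ is self-adjoint, so the terms containing $r^+$ cancel. As $u^+=c_m^2u^-$, the remaining terms sum to $\Tr(c_mY(\boldsymbol\psi,\boldsymbol\psi_1))$.

Apply this to each term of \eqref{Phi}, and expand the trace from $\F_{q^n}$ to $\F$. Writing $Y$ as a function on $P\times P$, we obtain $\Tr_{\co_\cZ}$ of $c_m$ times the top coefficient of
\[
\sum_{i,j}Y(\varphi^ie_1,\varphi^je_0)+b\sum_{i,j}\binom{j-i}2Y(\varphi^ie_0,\varphi^je_0).
\]
Now $\binom{j-i}2=\binom i2+\binom j2-ij+i$, and $Y$ is alternating. So this sum equals $Y(\partial_0e_1+b\partial_1e_0,\partial_0e_0)$, as required.
\end{proof}

\section{Equidistribution}

\subsection{Semilinear algebra}
Consider $\F_2$-vector spaces of dimension $O(h)$, each with an operator $T$. Say that a linear map $X$ between two of them has \emph{degree} $d\geq0$ if $XT-T^{2^d}X$ has rank $O(1)$. Degrees add under composition.

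\begin{lemma}\label{moore}
Let $X_0,\dots,X_D\colon U\to U'$ have degrees $0,\dots,D$, with $D$ fixed. Suppose that each nonzero $f\in\F_2[T]$ has kernel of dimension $O_f(1)$ on $U$. Then
\[
\dim\ker(X_0+\dots+X_D)\le\dim\ker X_0+o(h).
\]
\end{lemma}

\begin{proof}
Fix $k>D$. To $s_0,\dots,s_{k-1}\in\ker(\sum X_d)$, attach the vectors
\[
x_i=\sum_jT^{j2^i}s_j,\qquad 0\le i<k .
\]
The Vandermonde determinant $\det(T^{j2^i})$ is a nonzero polynomial, so this map has kernel of dimension $O_k(1)$. On a subspace of codimension $O_k(1)$, we have
\[
\sum_dX_dx_{i-d}=\sum_jT^{j2^i}\sum_dX_ds_j=0\qquad(D\le i<k).
\]
Thus each $x_i$ with $i\ge D$ is determined by its predecessors, modulo $\ker X_0$. It follows that
\[
k\dim\ker\Big(\sum X_d\Big)\le D\dim U+k\dim\ker X_0+O_k(1).
\]
Divide by $k$, and take $k$ large.
\end{proof}

\subsection{The key estimate}
The bias of a multilinear form is $\bias(\theta)=\EE(-1)^\theta$. It equals the probability that $\theta(c_1,\dots,c_{m-1},\cdot)=0$. For any $i<m$, it also equals the average of $2^{-\mathrm{rank}}$ of the bilinear form in $(c_i,c_m)$, taken over the other variables.

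\begin{proposition}\label{key}
The form $\theta$ of Proposition \ref{top} satisfies $\bias(\theta)\le q^{-\delta h+o(h)}$.
\end{proposition}

\begin{proof}
Throughout, $\epsilon_m=0$. The element $\boldsymbol\psi$ is defined over $\F$, and $\varphi\boldsymbol\psi_1=\boldsymbol\psi_1+b\boldsymbol\psi$. By Lemma \ref{classes}$(a)$, the constant coefficients $\psi,\psi_1$ form a pair as in (G4).

For $x\in\co_\cZ\otimes\F_{q^2}$, put $\Pi x=\sum_zx(z)/(t-z)$. Let $\cK x$ be the vector of constant terms of $\Pi x$ on $\cZ$. Write $\boldsymbol\psi=\Pi r+\eta$, where $\eta$ has poles only on $S'$ and lies in a space of dimension $O(\log h)$. With $y=ur$, equation \eqref{difference} reads
\begin{equation}\label{yeq}
y=\alpha^{-1}\sigma\big(\cK r+\beta r+\alpha u\,\sigma r+\eta|_\cZ\big),\qquad r=uy .
\end{equation}
For $J\subset\{1,\dots,m-1\}$, let $y_J$ and $\eta_J$ be obtained by setting $\epsilon_j=0$ for all $j\in J$. Define
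\[
\boldsymbol\psi^J=\Pi(uy_J)+\eta_J,\qquad\theta_J=\Tr_{\co_\cZ}\big(c_m\res(\boldsymbol\psi^J\boldsymbol\psi_1^Jdt)_\tp\big),
\]
where $\boldsymbol\psi_1^J$ is defined in the same way. The residues lie in $\co_\cZ$, since a square has no residues.

\emph{Step 1. We show that $\bias(\theta)\le2^{o(h)}\bias(\theta_{\{1,\dots,m-1\}})$.}
Fix all variables except $c_1$ and $c_m$. This time, write $X=X^-+\epsilon_1X^+$. All the $X^-$ are fixed, and all the $X^+$ are additive in $\gamma=c_1^2$. In particular,
\[
u^+=\gamma u^-,\qquad r^+=u^-(y^++\gamma y^-).
\]
Restrict to the subspace of $\gamma$ on which $\eta^+=\eta_1^+=0$. It has codimension $O(\log h)$.

Let $T$ act on $\co_\cZ$, on $\cC_m$, and on the space of $\gamma$ as multiplication by $t^2$. On the last two spaces this is defined only in bounded codimension, and we extend it arbitrarily. Multiplication operators and restriction to $\cZ$ have degree $0$. So does the map sending $Y_\tp$ to the functional $c_m\mapsto\Tr(c_mY_\tp)$. So does $\cK$, whose commutator with $t^2$ is the matrix $(z+z')_{z,z'}$, of rank at most $2$ over $\bar\F$. The map $\sigma$ has degree $1$.

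Regard $(\gamma,y^+,y_1^+,Y^+)$ as independent unknowns, with the last three over $\F_{q^2}$. Impose the $\epsilon_1$-coefficients of \eqref{yeq}, of its analogue for $\boldsymbol\psi_1$, and of \eqref{Yeq}, all with $\eta^+=\eta_1^+=0$. Also impose that $Y_\tp$ is orthogonal to $\cC_m$. Each $\gamma$ in our subspace with $\theta(c_1,\cdot)=0$ gives a solution.

This system is a sum of maps of degrees $0$, $1$ and $2$. Its degree $0$ part says that $y^+=y_1^+=0$, that $Y^+$ is the $\epsilon_1$-coefficient of $\res(\boldsymbol\psi^{\{1\}}\boldsymbol\psi_1^{\{1\}}dt)$, and that $\theta_{\{1\}}(c_1,\cdot)=0$. By Lemma \ref{moore}, the bilinear forms in $(c_1,c_m)$ satisfy
\[
\operatorname{rank}\theta\ge\operatorname{rank}\theta_{\{1\}}-o(h),
\]
uniformly in the other variables. Thus $\bias(\theta)\le2^{o(h)}\bias(\theta_{\{1\}})$.

The same argument passes from $\theta_J$ to $\theta_{J\cup\{i\}}$. Use $\gamma=c_i^2$ and the equations \eqref{yeq} for $y_J$ and $y_{1,J}$, and impose the condition $\theta_J(c_i,\cdot)=0$, which has degree $0$. Iterating proves the claim.

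\emph{Step 2. We bound $\bias(\theta_J)$ for $J=\{1,\dots,m-1\}$.}
Now $\boldsymbol\psi^J$ and $u\psi$ have the same polar parts on $\cZ\cup S'$, and their difference vanishes at $\infty$. Also $\boldsymbol\psi^J$ is regular on $\Sigma$. So
\[
u\boldsymbol\psi^J=\psi+\sum_{I\ne\emptyset}\rho_I\epsilon_I,
\]
where $\rho_I\in K$ vanishes at $\infty$, has at most double poles at the $v_i$ with $i\in I$, and has no other poles. Define $\rho_{1,I}$ similarly. Since $u^2=1$,
\[
\Xi:=(\boldsymbol\psi^J\boldsymbol\psi_1^J)_\tp=\rho_J\psi_1+\rho_{1,J}\psi+\sum_{\emptyset\ne I\subsetneq J}\rho_I\rho_{1,J\setminus I}.
\]
The form $c_m\Xi\,dt$ has poles only on $\cZ\cup\Sigma_m$. Therefore $\theta_J=\Tr\res_{\Sigma_m}(c_m\Xi\,dt)$.

Suppose this vanishes for all $c_m\in\cC_m$. By Serre duality, $\Xi\,dt$ agrees on $\Sigma_m$ with a form whose poles are bounded by $\mathfrak s$. Multiply by $\prod_{i<m}v_i^3$ and by the denominator of that form. We obtain a relation as in (G4), of degree at most $3h/400+O(\log h)$, in which $f_1$ is $\rho_J$ times a nonzero polynomial. So $\rho_J=0$.

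On the other hand, suppose $c_1,\dots,c_{m-1}$ are all nonzero. Put $\rho_{[0]}=\psi$ and $\rho_{[i]}=\rho_{\{1,\dots,i\}}$. Since $(1+\epsilon_ic_i^2)u\boldsymbol\psi^J$ is regular at $v_i$, so is $\rho_{[i]}+c_i^2\rho_{[i-1]}$. Thus $\rho_{[i]}\ne0$ unless $v_i^2$ divides $\rho_{[i-1]}$. For $i=1$, this is excluded by (G3). For $i>1$, it is excluded by induction and (G2), because $\rho_{[i-1]}$ has at most $2(d_1+\dots+d_{i-1})<2d_i$ zeros. So $\rho_J\ne0$.

We conclude that $\bias(\theta_J)\le\sum_{i<m}|\cC_i|^{-1}\le q^{-\delta h+o(h)}$.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon>0$. Choose $S,M$ by Lemma \ref{regular}, and $M_2$ by Proposition \ref{good}. This fixes $\kappa$ and $N_0$. Choose $k\geq1$ with $(N_0+1)2^{-k}<\varepsilon$, and define
\[
C_0=0,\qquad\ell_i=2C_i+2\kappa+1+k,\qquad C_{i+1}=2\ell_i\qquad(0\le i\le N_0).
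\]
Put $\nu=C_{N_0+1}$, and then choose $\delta$. For large $h$, at least $1-2\varepsilon$ of $\cA_h$ is good, and the good tuples are partitioned into their orbits under twisting by $\cC$. So it suffices to show that, for good $a$, the proportion of bad $c\in\cC$ is at most $\varepsilon+o(1)$.

The $N_0+1$ open intervals $(C_i,2\ell_i)$ are disjoint, so every bad $c$ has a gap for some $(C,\ell)=(C_i,\ell_i)$. Fix $i$, and let $\mathcal B$ be an atom containing a bad $c_0$ with a gap. Let $\Phi$ be attached to $c_0$, and write $\mathbf e(x)=\exp(2\pi\sqrt{-1}\,x)$. By Proposition \ref{congruence}, the proportion of $c\in\cC$ which lie in $\mathcal B$ and are bad with a gap is at most
\[
2^{-k}\sum_{j=0}^{2^k-1}\EE_c\Big[\mathbf 1_{\mathcal B}(c)\,\mathbf e\big(j\Phi(c)/2^{\ell+k}\big)\Big].
\]
The term $j=0$ contributes $2^{-k}|\mathcal B|/|\cC|$.

For $j\ne0$, the fraction $j/2^{\ell+k}$ has denominator $2^{m+1}$, with $\ell\le m<\ell+k$. The function $\mathbf 1_{\mathcal B}$ is an average of unimodular multiples of phases $\mathbf e(f(c)/2^\ell)$, where $f=\sum_gf_g(-1)^{c(g)}$. So we must bound $\EE_c\,\mathbf e(\Phi^*(c)/2^{m+1})$, where $\Phi^*$ has this shape and $\Phi^*_g\equiv\Phi_g\pmod2$. Applying Cauchy-Schwarz along each of $\cC_1,\dots,\cC_m$ gives
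\[
\big|\EE_c\,\mathbf e(\Phi^*(c)/2^{m+1})\big|^{2^m}\le\bias(\theta_\Phi).
\]
For each product $AB$ in Proposition \ref{top}, expand $(-1)^{AB}$ in the four characters of $(A,B)\in\F_2^2$. Each of $A$ and $B$ omits a variable, so $m$ more applications of Cauchy-Schwarz remove them. Hence
\[
\bias(\theta_\Phi)\le h^{O(1)}\bias(\theta)^{1/2^m},
\]
which is exponentially small in $h$ by Proposition \ref{key}.

There are only $2^{O(\log^2h)}$ atoms, so the terms with $j\ne0$ contribute $o(1)$ in total. Summing over atoms and over $i$, the proportion of bad $c$ is at most $(N_0+1)2^{-k}+o(1)$. This proves the first assertion.

Suppose $r(E_a)\le1$. Then $\operatorname{rank}E_a(K)=r(E_a)$, by Tate's inequality $\operatorname{rank}\le r$ when $r=0$, and by Qiu's theorem \cite{Qiu} when $r=1$. By Kato and Trihan \cite{KT}, equality of the ranks implies finiteness of the Tate-Shafarevich group and the leading term formula.
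\end{proof}

\begin{proof}[Proof of Theorem \ref{twists}]
Consider pairs consisting of an integral Weierstrass equation of height $h$ and a polynomial $\gamma$ of degree at most $h$. There are $q|\cA_h|$ of them. Twisting by $\gamma/a_1$ maps them to $\cA_h$, with fibers of size at most $q^{1+\deg\gcd(a_1,a_3^2)}$. This is bounded outside an arbitrarily small proportion of the pairs. So, by Theorem \ref{main}, almost all pairs give a curve with $r\le1$. There are $\asymp q^{10h}$ curves of height $h$, and each has $\asymp q^{6h}$ minimal equations. The theorem now follows from Markov's inequality.
\end{proof}

\end{document}
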